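\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[top=1in,bottom=1in,left=1in,right=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Monotonicity and nonexistence in a half-space]
{Monotonicity and nonexistence without boundedness \\ in the three-dimensional half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that positive classical solutions of $-\Delta u=f(u)$ in $\R^3_+$ which vanish on the
boundary are increasing in the normal direction, for nonlinearities of power-like, noncritical growth
with $f(0)\ge0$. No growth or stability condition is imposed on the solution.
We deduce that the Dirichlet problem for the Lane-Emden equation in $\R^3_+$ has no positive solution
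for any $p>1$, which was known only for $p\le5$. The same holds for the Lane-Emden system off the
critical hyperbola, and for a range of supercritical exponents in every higher dimension.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with the monotonicity and the nonexistence of solutions of the problem
\begin{equation}\label{pb}
\begin{cases}
-\Delta u=f(u),\quad u>0, & x\in\R^n_+:=\{(x',x_n)\in\R^n;\ x_n>0\},\\
u=0, & x\in\partial\R^n_+,
\end{cases}
\end{equation}
where $f$ is locally Lipschitz on $[0,\infty)$ and $f(0)\ge0$.
Solutions are always understood to belong to $C^2(\R^n_+)\cap C(\overline{\R^n_+})$,
and we call $u$ monotone if $\partial_nu>0$. We begin with what is known about \eqref{pb}.

\begin{itemize}
\item[$\bullet$] All solutions are monotone if $f$ is globally Lipschitz (see \cite{BCN}).
For locally Lipschitz $f$, this is true of solutions which are bounded on finite strips
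(see \cite{Da,Fa}). The latter condition was weakened, but not removed, in \cite{SV}.

\item[$\bullet$] If $n=2$, all solutions are monotone \cite{DS,FS}.

\item[$\bullet$] If $n\le3$ and $f\in C^1$, every {\it bounded} solution depends only on $x_n$ \cite{BCN}.
See \cite{A1,A2} for recent work on bounded solutions in higher dimensions.
\end{itemize}

\noindent The main example is the Lane-Emden equation, $f(u)=u^p$ with $p>1$.

\begin{itemize}
\item[$\bullet$] There is no solution if $p\le p_S:=(n+2)/(n-2)$ \cite{GS}.

\item[$\bullet$] For $p>p_S$, there is no solution which is bounded \cite{CLZ}, monotone \cite{DSS},
or stable outside a compact set \cite{DFP}.
\end{itemize}

\noindent The situation is similar for the Lane-Emden system
\begin{equation}\label{LES}
\begin{cases}
-\Delta u=v^p,\quad -\Delta v=u^q,\quad u,v>0, & x\in\R^n_+,\\
u=v=0, & x\in\partial\R^n_+.
\end{cases}
\end{equation}

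\begin{itemize}
\item[$\bullet$] Below the critical hyperbola $\frac1{p+1}+\frac1{q+1}=\frac{n-2}n$, unbounded solutions
can be treated by means of the universal estimates which follow from Liouville theorems in $\R^n$
\cite{PQS}. Such estimates are false on and above the hyperbola.

\item[$\bullet$] Without upper restriction on the exponents, nonexistence has been proved for solutions
which are bounded \cite{CLZ}, monotone \cite{LS}, or stable outside a compact set \cite{CHZ}.
\end{itemize}

\noindent Thus, for $n\ge3$, each of the above results on supercritical nonlinearities assumes something about the solution.
This leads to the following question, which is recorded as open for the Lane-Emden equation in \cite{LS}:
\begin{equation}\label{OQ}
\hbox{For $n\ge3$ and supercritical $f$, is every solution of \eqref{pb} monotone?}
\end{equation}

We show that the answer is yes in dimension three, for nonlinearities of power-like growth.
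Set $F(s)=\int_0^sf(t)\,dt$.

\begin{thm}\label{thm1}
Let $n=3$. Let $f$ be locally Lipschitz on $[0,\infty)$, with $f(0)\ge0$, and positive and nondecreasing
for large $s$. Assume that
\begin{equation}\label{hypf}
6<\liminf_{s\to\infty}\frac{sf(s)}{F(s)}\le\limsup_{s\to\infty}\frac{sf(s)}{F(s)}<\infty
\qquad\hbox{or}\qquad \limsup_{s\to\infty}\frac{sf(s)}{F(s)}<6 .
\end{equation}
Then every solution of \eqref{pb} is monotone. If moreover $f\in C^1([0,\infty))$ and
$f(s)/s\to\infty$ as $s\to\infty$, then every solution is bounded and depends only on $x_3$.
\end{thm}

Both conclusions apply for instance to $f(s)=s^p+\lambda s$ with $1<p\ne5$ and $\lambda\in\R$.
For pure powers we obtain the following Liouville theorem.
Its first part settles the half-space problem for the Lane-Emden equation in dimension three.

\begin{thm}\label{thm2}
{\rm(i)} If $n=3$ and $f(u)=u^p$, then \eqref{pb} has no solution, for any $p>1$.

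{\rm(ii)} If $n=3$, $p,q>0$ and $\frac1{p+1}+\frac1{q+1}\ne\frac13$, then \eqref{LES} has no solution.

{\rm(iii)} If $n\ge4$, $p\ge q>0$ and
$$\frac1{p+1}+\frac1{q+1}<\frac{n-2}n,\qquad \frac{2(p+1)}{pq-1}>n-3,$$
then \eqref{LES} has no solution.
\end{thm}

The range in (iii) is nonempty in each dimension: it contains all $(p,q)$ with
$\frac2{n-2}<q\le\frac2{n-3}$ and $p$ large. An example is the biharmonic case $q=1$ with $n=5$ and $p>9$.

\begin{rem}
We do not answer \eqref{OQ} in full. Theorem~\ref{thm1} excludes nonlinearities of exponential
or of critical growth. For $n\ge4$ the two conditions in (iii) are incompatible when $p=q$,
so we obtain nothing new for the scalar equation. The critical hyperbola is not covered for $p\ne q$.
\end{rem}

The proof is built on the idea by which Porretta and Souplet \cite{PS} removed the boundedness
assumption from the classification of solutions of $-\Delta u=|\nabla u|^p$ in a half-space.
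They use a version of the doubling lemma of \cite{PQS} in which the ratio tends to $1$.
After rescaling, this produces an interior extremum, which the strong maximum principle and the
boundary condition forbid. In \cite{PS} the argument is applied to $|u|$. This cannot work here, since
solutions of $-\Delta u=u^p$ may well have interior maxima. We apply it instead to the
{\it height} $h(x')$ up to which the moving planes inequalities hold on the vertical line over $x'$.
By the strong maximum principle, $h$ has no finite local minimum (Lemma~\ref{lemHopf}).
If $h\not\equiv\infty$, rescaling around almost minimal points produces one (Lemma~\ref{lemKey}).

The difficulty is that the rescaled solutions need not be locally bounded. We show that they are
bounded away from a closed set of zero length (Lemma~\ref{lemCompact}). Some vertical cylinder avoids
this set, and it turns out that we need convergence only near the cylinder, not inside it.
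The underlying integral estimate (Lemma~\ref{lemAv}) combines the Pohozaev identity with Sobolev
inequalities on spheres and a feedback argument. This technique, and the condition
$2(p+1)/(pq-1)>n-3$, come from the work of Serrin and Zou \cite{SZ} and Souplet \cite{So} on
subcritical systems in $\R^n$. Lemma~\ref{lemEps} is an $\eps$-regularity statement in the spirit of \cite{Pa}.

\section{Proof of Theorems~\ref{thm1} and \ref{thm2}}

In order to treat both theorems together, we let $n\ge3$, $K\ge0$ and fix a solution of
\begin{equation}\label{sys}
\begin{cases}
-\Delta u+Ku=g_1(v),\quad -\Delta v+Kv=g_2(u),\quad u,v>0, & x\in\R^n_+,\\
u=v=0, & x\in\partial\R^n_+.
\end{cases}
\end{equation}
We set $G_i(s)=\int_0^sg_i(t)\,dt$ and make the following assumptions in all the lemmas.

\begin{itemize}
\item[(A1)] The functions $g_1,g_2:[0,\infty)\to[0,\infty)$ are continuous and nondecreasing, and
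$$g_1(ts)\le Dt^pg_1(s),\qquad g_2(ts)\le Dt^qg_2(s),\qquad t\ge1,\ s\ge0,$$
where $D\ge1$, $p\ge q>0$, $pq>1$ and $\alpha:=\frac{2(p+1)}{pq-1}>n-3$.

\item[(A2)] There are $a_1,a_2\in\R$ with $a_1+a_2=n-2$, $\delta>0$, $L\ge0$ and a fixed sign such that, in $\R^n_+$,
\begin{align*}
&\pm\bigl(a_1vg_1(v)+a_2ug_2(u)-nG_1(v)-nG_2(u)\bigr)\\
&\qquad\ge\delta\bigl(vg_1(v)+ug_2(u)\bigr)-L\bigl(uv+g_1(0)v+g_2(0)u\bigr).
\end{align*}

\item[(A3)] If $n\ge4$, then $K=L=0$ and the sign in (A2) is $+$.
\end{itemize}

By boundary regularity, $u,v\in C^1(\overline{\R^n_+})$.
We denote by $\bar w(x,r)$ the average of a function $w$ over $B_r(x)$.
Two standard facts will be used. The first one is the weak Harnack inequality
(\cite[Theorem~8.18]{GT} and a chain of balls). If $w\ge0$ and $-\Delta w+\kappa w\ge0$ in a
domain $\Omega$, with $0\le\kappa\le\Lambda$, then for open $\omega\Subset\Omega$,
\begin{equation}\label{WH}
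\|w\|_{L^s(\omega)}\le C(\omega,\Omega,s,\Lambda)\inf_\omega w,\qquad 1\le s<\tfrac n{n-2}.
\end{equation}
The second one is that, if $w\in L^1_{loc}$ and $-\Delta w\le\mu$ near $\overline B_r(x)$ for a measure $\mu\ge0$, then
\begin{equation}\label{mean}
\bar w(x,\theta r)\le\bar w(x,r)+C(n)(\theta r)^{2-n}\mu(B_r(x)),\qquad 0<\theta<1.
\end{equation}
To see this, test with the Newtonian potential of the difference of the normalized
characteristic functions of the two balls. This potential lies between $0$ and $C(\theta r)^{2-n}$
and vanishes outside $B_r(x)$.

Fix $\Lambda\ge0$. We say that $(x,r)$ is {\it admissible} if $0<8r\le x_n$ and $(K+L)r^2\le\Lambda$, and we then set
$$\sigma(x,r)=\frac{r^2g_1(\bar v(x,r))}{\bar u(x,r)},\qquad
\tau(x,r)=\frac{r^2g_2(\bar u(x,r))}{\bar v(x,r)}.$$
In the next two lemmas, the positive constants $c,C,\eps_0$ depend only on $n$, $\Lambda$
and the constants in (A1)--(A2). We first estimate how the averages change with the radius.

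\begin{lemma}\label{lemAv}
Let $(x,r)$ be admissible. Then $\sigma(x,r)+\tau(x,r)\le C$ and, for all $\theta\in(0,1)$,
\begin{equation}\label{av}
c\le\frac{\bar u(x,\theta r)}{\bar u(x,r)}\le1+C\theta^{2-n}\sigma(x,r)^{\frac1{p+1}},\qquad
c\le\frac{\bar v(x,\theta r)}{\bar v(x,r)}\le1+C\theta^{2-n}\tau(x,r)^{\frac1{q+1}}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1. Normalization.} Omitting the argument $(x,r)$, we put $\kappa=Kr^2$ and
$$U(y)=\frac{u(x+ry)}{\bar u},\quad V(y)=\frac{v(x+ry)}{\bar v},\quad
\phi(t)=\frac{r^2g_1(\bar vt)}{\bar u},\quad \psi(t)=\frac{r^2g_2(\bar ut)}{\bar v}.$$
Then $\phi(1)=\sigma$, $\psi(1)=\tau$ and
$$-\Delta U+\kappa U=\phi(V),\qquad -\Delta V+\kappa V=\psi(U)\qquad\hbox{in }B_8.$$
Since $U,V$ have average $1$ over $B_1$, inequality \eqref{WH} shows that $U,V\ge c$ in $B_4$, with $c\le 1$.
It also bounds $U,V$ in $L^1(B_4)$, and in $L^2(B_4)$ if $n=3$.
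Testing the equations with a cut-off function, we get
\begin{equation}\label{L1}
\int_{B_3}\bigl(\phi(V)+\psi(U)\bigr)\le C.
\end{equation}
By (A1) we have $\phi(V)\ge\phi(c)\ge c^p\sigma/D$ in $B_3$. Hence $\sigma\le C$, and likewise $\tau\le C$.

For $1\le R\le2$, let
$$E(R)=1+\int_{B_R}\bigl(V\phi(V)+U\psi(U)\bigr).$$
From (A1) and $V\ge c$ we get $\phi(V)\le C\sigma V^p$, that is,
$\phi(V)^{1+1/p}\le C\sigma^{1/p}V\phi(V)$. Arguing in the same way for $\psi$, we obtain
\begin{equation}\label{high}
\|\phi(V)\|_{L^{1+1/p}(B_R)}\le C\sigma^{\frac1{p+1}}E(R)^{\frac p{p+1}},\qquad
\|\psi(U)\|_{L^{1+1/q}(B_R)}\le C\tau^{\frac1{q+1}}E(R)^{\frac q{q+1}}.
\end{equation}
The lower bounds in \eqref{av} follow from $U,V\ge c$. The upper bounds follow from \eqref{mean},
\eqref{high} and H\"older's inequality, once we know that
\begin{equation}\label{Ebound}
E(1)\le C.
\end{equation}
The remaining steps prove \eqref{Ebound}.

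\smallskip
{\it Step 2. Pohozaev identity.} Let $\Phi,\Psi$ be the primitives of $\phi,\psi$ vanishing at $0$, and let
$$J=(y\cdot\nabla V+a_1V)\nabla U+(y\cdot\nabla U+a_2U)\nabla V
+\bigl(\Phi(V)+\Psi(U)-\kappa UV-\nabla U\cdot\nabla V\bigr)y.$$
Using the equations and $a_1+a_2=n-2$, we compute
$$-\operatorname{div}J=a_1V\phi(V)+a_2U\psi(U)-n\Phi(V)-n\Psi(U)+2\kappa UV.$$
Multiplying (A2) by $r^2/(\bar u\bar v)$, we therefore have
$$\mp\operatorname{div}J\ge\delta\bigl(V\phi(V)+U\psi(U)\bigr)-(2K+L)r^2UV-L\bigl(\phi(0)V+\psi(0)U\bigr).$$
The last two terms vanish if $n\ge4$, and are bounded in $L^1(B_2)$ if $n=3$.
We integrate over $B_\rho$, with $1\le\rho\le2$, and write $S_\rho=\partial B_\rho$. This gives
\begin{equation}\label{poho}
E(\rho)\le C+C\int_{S_\rho}(U+|\nabla U|)(V+|\nabla V|)+C\chi\int_{S_\rho}\bigl(\Phi(V)+\Psi(U)\bigr),
\end{equation}
where $\chi=1$ if $n=3$ and $\chi=0$ if $n\ge4$. Indeed, for $n\ge4$ the upper sign holds, so that
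the boundary integral of $\Phi(V)+\Psi(U)\ge0$ has a negative coefficient and can be dropped.

\smallskip
{\it Step 3. Choice of exponents.} Let $\gamma=\frac{n-3}{n-1}$. We claim that there are $\xi,\eta\in(0,\frac{n-2}{n-1})$ with
\begin{equation}\label{expo}
\xi\le\tfrac1{p+1},\qquad\eta\le\tfrac1{q+1},\qquad\xi+\eta\ge\gamma,\qquad p\xi+q\eta<1.
\end{equation}
Note that $p>1$. If $n=3$, take $\xi=\eta=\frac1{2p(p+1)}$.
If $n\ge4$ and $\gamma\le\frac1{q+1}$, take $\eta=\gamma$ and $\xi$ small.
Otherwise take $\eta=\frac1{q+1}$ and $\xi=\gamma-\eta$.
In that case the last inequality in \eqref{expo} reads $\xi<\frac1{p(q+1)}$.
This is equivalent to $\alpha>n-3$, and it implies the first inequality because $pq>1$.

\smallskip
{\it Step 4. Feedback.} Set $s_1=\frac1{1-\xi}$ and $s_2=\frac1{1-\eta}$, so that $1<s_i<n-1$.
Let $1\le R_0<R\le2$ and $R_1=(R_0+R)/2$. Below, $m$ denotes various positive exponents depending only on $n,p$.
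Interpolation between \eqref{L1} and \eqref{high} gives
$$\|\Delta U\|_{L^{s_1}(B_R)}\le CE(R)^{p\xi},\qquad\|\Delta V\|_{L^{s_2}(B_R)}\le CE(R)^{q\eta}.$$
(The terms $\kappa U$, $\kappa V$ occur only if $n=3$, and are then bounded in $L^2$.)
We split $U$ and $V$ in $B_R$ into a Newtonian potential and a harmonic function.
The Calder\'on-Zygmund inequality and the $L^1$ bounds on $U,V$ yield
$$\|U\|_{W^{2,s_1}(B_{R_1})}\le\frac{CE(R)^{p\xi}}{(R-R_0)^m},\qquad
\|V\|_{W^{2,s_2}(B_{R_1})}\le\frac{CE(R)^{q\eta}}{(R-R_0)^m}.$$
By Fubini's theorem and Chebyshev's inequality, there is $\rho\in(R_0,R_1)$ such that
$$\sum_{i=0}^2\|D^iU\|_{L^{s_1}(S_\rho)}\le\frac{CE(R)^{p\xi}}{(R-R_0)^m},\qquad
\sum_{i=0}^2\|D^iV\|_{L^{s_2}(S_\rho)}\le\frac{CE(R)^{q\eta}}{(R-R_0)^m}.$$
We apply the Sobolev embedding $W^{1,s_i}(S_\rho)\subset L^{s_i^*}(S_\rho)$, where
$\frac1{s_i^*}=\frac1{s_i}-\frac1{n-1}$, to $U,V$ and to their first derivatives.
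Since $\xi+\eta\ge\gamma$, we have $\frac1{s_1^*}+\frac1{s_2^*}\le1$. So the first integral in \eqref{poho}
is at most $C(R-R_0)^{-m}E(R)^{p\xi+q\eta}$.
If $n=3$, we also have $W^{2,s_i}(S_\rho)\subset L^\infty(S_\rho)$ and
$\Phi(V)+\Psi(U)\le C(U+V)^{p+1}$. Since $p(p+1)\xi=\frac12$, the second integral is then at most
$C(R-R_0)^{-m}E(R)^{1/2}$. In all cases,
$$E(R_0)\le C(R-R_0)^{-m}E(R)^\nu,\qquad\nu:=\max\{p\xi+q\eta,\tfrac12\}<1.$$
The numbers $\ell_j=\log E(2-2^{-j})$ thus satisfy $\ell_j\le C(j+1)+\nu\ell_{j+1}$.
They form a bounded sequence, because $E(2)<\infty$. Hence $\ell_0\le C\sum_{j\ge0}(j+1)\nu^j$, which is \eqref{Ebound}.
\end{proof}

When $\sigma$ and $\tau$ are small, \eqref{av} can be iterated down to a pointwise bound.

\begin{lemma}\label{lemEps}
There is $\eps_0>0$ such that, if $(x,r)$ is admissible and $\sigma(x,r)+\tau(x,r)\le\eps_0$, then
$u(x)\le C\bar u(x,r)$ and $v(x)\le C\bar v(x,r)$.
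\end{lemma}

\begin{proof}
With $c,C$ as in \eqref{av}, fix $\theta\in(0,1)$ and then $\eps_0\le1$ such that
$$2^pD\theta^2/c\le\tfrac12,\qquad C\theta^{2-n}\eps_0^{1/(p+1)}\le1.$$
Let $\omega_j=(\sigma+\tau)(x,\theta^jr)$. Suppose that $\omega_j\le2^{-j}\eps_0$.
When the radius passes from $\theta^jr$ to $\theta^{j+1}r$, each of the averages of $u$ and $v$ is
multiplied by a factor between $c$ and $1+2^{-j/(p+1)}\le2$.
By (A1), it follows that $\omega_{j+1}\le(2^pD\theta^2/c)\,\omega_j\le2^{-j-1}\eps_0$.
By induction this holds for all $j$, so that
$$u(x)=\lim_{j\to\infty}\bar u(x,\theta^jr)\le\bar u(x,r)\prod_{j\ge0}\bigl(1+2^{-j/(p+1)}\bigr).$$
The same applies to $v$.
\end{proof}

We next consider sequences of rescalings. Let $z_k\in\overline{\R^n_+}$ and $\rho_k>0$ be such that
$\Lambda:=\sup_k(K+L)\rho_k^2<\infty$. With $e_n=(0,\dots,0,1)$, we set
\begin{equation}\label{resc}
\begin{aligned}
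P_k&=\bar u(z_k+\rho_ke_n,\rho_k/8), &\qquad U_k(y)&=P_k^{-1}u(z_k+\rho_ky),\\
Q_k&=\bar v(z_k+\rho_ke_n,\rho_k/8), & V_k(y)&=Q_k^{-1}v(z_k+\rho_ky).
\end{aligned}
\end{equation}
Let also $\kappa_k=K\rho_k^2$, $\phi_k(t)=\rho_k^2g_1(Q_kt)/P_k$ and $\psi_k(t)=\rho_k^2g_2(P_kt)/Q_k$. Then
\begin{equation}\label{sysk}
-\Delta U_k+\kappa_kU_k=\phi_k(V_k),\qquad-\Delta V_k+\kappa_kV_k=\psi_k(U_k)\qquad\hbox{in }\R^n_+.
\end{equation}
Lemma~\ref{lemAv} gives $\phi_k(1)+\psi_k(1)\le C$. Hence, by (A1),
\begin{equation}\label{growthk}
\phi_k(t)\le C(1+t)^p,\qquad\psi_k(t)\le C(1+t)^q,\qquad t\ge0.
\end{equation}
Moreover, by \eqref{WH}, $U_k$ and $V_k$ are bounded in $L^1_{loc}(\R^n_+)$ and
\begin{equation}\label{lower}
\inf_k\,\inf_\omega\,\min(U_k,V_k)>0\qquad\hbox{for each }\omega\Subset\R^n_+.
\end{equation}
The following lemma shows that these sequences can be unbounded only near a very small set.

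\begin{lemma}\label{lemCompact}
After extraction of a subsequence, there is a relatively closed set $\Sigma\subset\R^n_+$, of
one-dimensional Hausdorff measure $\mathcal H^1(\Sigma)=0$, such that $(U_k)$ and $(V_k)$ are
uniformly bounded on each compact subset of $\R^n_+\setminus\Sigma$.
\end{lemma}

\begin{proof}
Testing \eqref{sysk} with cut-off functions, we see that $\phi_k(V_k)$ and $\psi_k(U_k)$, hence also
$\Delta U_k$ and $\Delta V_k$, are bounded in $L^1_{loc}(\R^n_+)$.
Along a subsequence, we thus have $U_k\to U$ and $V_k\to V$ in $L^1_{loc}(\R^n_+)$, and $\phi_k(V_k)$ converges
weakly to a Radon measure $\mu\ge0$ with $-\Delta U\le\mu$.
Let $\Sigma$ be the set of points of $\R^n_+$ having no neighborhood on which $(U_k+V_k)$ is
uniformly bounded. It is relatively closed, and we only need to show that $\mathcal H^1(\Sigma)=0$.

Since $\alpha>n-3$, we may fix $d\in(0,1)$ with $n-2-d<\alpha$. Let
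$$Z=\bigl\{y\in\R^n_+;\ \mu(B_r(y))>r^d\hbox{ for arbitrarily small values of }r\bigr\}.$$
Let $\omega\Subset\R^n_+$ and let $\eps>0$ be small. By Vitali's lemma, $Z\cap\omega$ is covered by balls
$B_{5r_i}(y_i)$ with $y_i\in\omega$ and $r_i<\eps$, where the $B_{r_i}(y_i)$ are disjoint and $\mu(B_{r_i}(y_i))>r_i^d$.
Then $\sum r_i\le C(\omega)\eps^{1-d}$, so $\mathcal H^1(Z)=0$. It now suffices to prove that $\Sigma\subset Z$.

Fix $y\in\R^n_+\setminus Z$; constants may now depend on $y$. Put
$$r_j=2^{-j}\min(1,y_n/16),\qquad X_j=\bar U(y,r_j),\qquad Y_j=\bar V(y,r_j).$$
By \eqref{lower}, $X_j,Y_j\ge c$. For $\tilde y$ close to $y$, the pair $(z_k+\rho_k\tilde y,\rho_kr_j)$
is admissible. By \eqref{growthk}, the corresponding values of $\sigma$ and $\tau$ satisfy
\begin{equation}\label{sigk}
\sigma\le Cr_j^2\,\frac{(1+\bar V_k(\tilde y,r_j))^p}{\bar U_k(\tilde y,r_j)},\qquad
\tau\le Cr_j^2\,\frac{(1+\bar U_k(\tilde y,r_j))^q}{\bar V_k(\tilde y,r_j)}.
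\end{equation}
We take $\tilde y=y$, use \eqref{av} with $\theta=\frac12$ and let $k\to\infty$. This gives
$X_{j+1}\le X_j\bigl(1+C(r_j^2Y_j^p/X_j)^{1/(p+1)}\bigr)$ and a similar inequality for $Y_{j+1}$. Consequently,
\begin{equation}\label{rec}
X_{j+1}^{\frac1{p+1}}\le X_j^{\frac1{p+1}}+C\bigl(r_j^2Y_j^p\bigr)^{\frac1{p+1}},\qquad
Y_{j+1}^{\frac1{q+1}}\le Y_j^{\frac1{q+1}}+C\bigl(r_j^2X_j^q\bigr)^{\frac1{q+1}}.
\end{equation}
Let $b_1$ be the infimum of the numbers $b>0$ such that $X_j=O(r_j^{-b})$, and define $b_2$ in the same way from $Y_j$.
Since $y\notin Z$, inequality \eqref{mean} gives $X_{j+1}\le X_j+Cr_j^{2-n+d}$ for large $j$.
Hence $b_1\le n-2-d<\alpha$. On the other hand, summing \eqref{rec} we get
$$b_2\le(qb_1-2)_+,\qquad b_1\le(pb_2-2)_+.$$
If $b_1>0$, then $b_2>0$ and $b_1\le pqb_1-2p-2$, which means that $b_1\ge\alpha$.
Therefore $b_1=0$, and then $b_2=0$.

It follows that $r_j^2(Y_j^p/X_j+X_j^q/Y_j)\to0$. For fixed $j$, the averages $\bar U_k(\cdot,r_j)$ and
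$\bar V_k(\cdot,r_j)$ converge uniformly near $y$ to continuous functions.
We can thus fix $j$ such that \eqref{sigk} gives $\sigma+\tau\le\eps_0$ for all $\tilde y$ in a
neighborhood of $y$ and all large $k$. By Lemma~\ref{lemEps}, $U_k$ and $V_k$ are uniformly bounded
near $y$. Hence $y\notin\Sigma$.
\end{proof}

We now introduce the quantity to which the argument of \cite{PS} will be applied.
For a $C^1$ function $w$ and $s,t\ge0$, let
$$[w](x',s,t)=\int_0^1\partial_nw\bigl(x',s+\theta(t-s)\bigr)\,d\theta.$$
This continuous function equals $\frac{w(x',t)-w(x',s)}{t-s}$ if $s\ne t$, and $\partial_nw(x',s)$ if $s=t$.
With the convention $\inf\emptyset=\infty$, we define
$$h(x')=\inf\Bigl\{\frac{s+t}2;\ s,t\ge0,\ \min\bigl([u],[v]\bigr)(x',s,t)\le0\Bigr\},\qquad x'\in\R^{n-1}.$$
By continuity, the infimum is attained when it is finite, and $h$ is lower semicontinuous.
By Hopf's lemma, $\partial_nu,\partial_nv>0$ on $\partial\R^n_+$, so $h>0$.
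Therefore $1/h$ is bounded on compact sets.

Write $w^\lambda(x)=w(x',2\lambda-x_n)$. If $h\ge\lambda>0$ on an open set $\omega\subset\R^{n-1}$,
then $u^\lambda\ge u$ and $v^\lambda\ge v$ in $\omega\times(0,\lambda)$. Since $g_1,g_2$ are nondecreasing, it follows that
\begin{equation}\label{super}
\hbox{$u^\lambda-u$ and $v^\lambda-v$ are nonnegative supersolutions of $-\Delta+K$ in $\omega\times(0,\lambda)$.}
\end{equation}

\begin{lemma}\label{lemHopf}
{\rm(i)} Let $\omega\subset\R^{n-1}$ be open, $\lambda>0$, $\kappa\ge0$, and let
$W\in C^1(\omega\times[0,2\lambda])$ satisfy $W(\cdot,0)=0<W(\cdot,2\lambda)$.
Assume that $W^\lambda-W$ is a nonnegative weak supersolution of $-\Delta+\kappa$ in $\omega\times(0,\lambda)$.
Then $[W](x',s,t)>0$ whenever $x'\in\omega$, $s,t\ge0$ and $s+t=2\lambda$.

{\rm(ii)} The function $h$ has no local minimum at which it is finite.
\end{lemma}

\begin{proof}
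(i) The function $W^\lambda-W$ is positive on $\omega\times\{0\}$. By the strong maximum principle it is
positive in $\omega\times[0,\lambda)$, which is the assertion for $s\ne t$.
It vanishes on $\omega\times\{\lambda\}$, so Hopf's lemma gives $\partial_nW(\cdot,\lambda)>0$.
(The usual barrier proof of Hopf's lemma applies to $C^1$ weak supersolutions.)

(ii) Suppose that $h\ge\lambda:=h(x_0')$ in a ball centered at $x_0'$, with $\lambda<\infty$.
By \eqref{super} and (i), $[u]$ and $[v]$ are positive at all $(x_0',s,t)$ with $s+t=2\lambda$.
This is impossible, since the infimum defining $h(x_0')$ is attained.
\end{proof}

The points around which we rescale are provided by \cite[Lemma~4]{PS}, which reads as follows.

\begin{lemma}\label{lemDoubling}
Let $M:\R^{N}\to[0,\infty)$ be locally bounded, let $k>0$ and $\ell>1$, and assume that $M(x_0)>0$.
Then some $x\in\R^N$ satisfies $M(x)\ge M(x_0)$ and $M\le\ell M(x)$ on the closed ball of center $x$ and radius $k/M(x)$.
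\end{lemma}

\begin{proof}
Otherwise, starting from $x_0$, we find points with $M(x_{j+1})>\ell M(x_j)$ and $|x_{j+1}-x_j|\le k/M(x_j)$.
They form a bounded sequence along which $M\to\infty$.
\end{proof}

We can now prove the central result of this section.

\begin{lemma}\label{lemKey}
We have $h\equiv\infty$. In particular, $\partial_nu>0$ and $\partial_nv>0$ in $\overline{\R^n_+}$.
\end{lemma}

\begin{proof}
Suppose that $h(x_0')<\infty$ for some $x_0'$.

\smallskip
{\it Step 1. Rescaling.} For each integer $k\ge3$, we apply Lemma~\ref{lemDoubling} to $M=1/h$ with $\ell=1+1/k$.
We obtain $x_k'\in\R^{n-1}$ such that $\rho_k:=h(x_k')\le h(x_0')$ and such that
$h_k(y'):=\rho_k^{-1}h(x_k'+\rho_ky')$ satisfies
\begin{equation}\label{hk}
h_k(0)=1,\qquad h_k(y')\ge\frac k{k+1}\quad\hbox{for }|y'|\le k.
\end{equation}
Define $U_k,V_k$ by \eqref{resc} with $z_k=(x_k',0)$. They vanish on $\partial\R^n_+$, and $h_k$ is
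associated with $(U_k,V_k)$ in the same way as $h$ with $(u,v)$.
Since $(\rho_k)$ is bounded, Lemma~\ref{lemCompact} applies. We pass to the subsequence it provides,
and may assume that $\kappa_k\to\kappa$.

\smallskip
{\it Step 2. Convergence near a cylinder.} Since $\mathcal H^1(\Sigma)=0$, the images of $\Sigma$ under the
Lipschitz maps $y\mapsto|y'|$ and $y\mapsto y_n$ are null sets. So there are $R\in(1,2)$ and
$t_0\in(\frac14,\frac12)$ such that $\Sigma$ meets neither $\{|y'|=R\}$ nor $\{y_n=t_0\}$.

In particular, $U_k,V_k$ are uniformly bounded on $\{|y'|\le3,\ y_n=t_0\}$.
By \eqref{hk} they are increasing in $y_n$ on $\{|y'|\le3,\ 0\le y_n\le t_0\}$, hence uniformly bounded there.
They are also uniformly bounded in a neighborhood of $\{|y'|=R,\ t_0\le y_n\le3\}$.
Consequently, for some $\eps\in(0,\frac12)$, they are uniformly bounded on
$$\bigl\{R-2\eps<|y'|<R+2\eps,\ 0\le y_n\le3\bigr\}.$$
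By \eqref{sysk} and \eqref{growthk}, so are their Laplacians.
Let $\omega=\{R-\eps<|y'|<R+\eps\}$. By interior and boundary elliptic estimates, a subsequence of
$(U_k,V_k)$ converges in $C^1(\overline\omega\times[0,2])$ to a pair $(U,V)$.
The functions $U,V$ are weak supersolutions of $-\Delta+\kappa$. They vanish for $y_n=0$ and, by \eqref{lower},
they are positive for $y_n>0$.

\smallskip
{\it Step 3. Strict inequalities on the cylinder.} Let $\lambda\in(0,1]$ and $\lambda_k=\lambda k/(k+1)$.
By \eqref{hk} and \eqref{super}, $U_k^{\lambda_k}-U_k$ is a nonnegative supersolution of
$-\Delta+\kappa_k$ in $\omega\times(0,\lambda_k)$. Passing to the limit, we see that $U$ satisfies the
assumptions of Lemma~\ref{lemHopf}(i), and the same is true of $V$.
In addition, $\partial_nU,\partial_nV>0$ on $\omega\times\{0\}$ by Hopf's lemma.
Therefore $[U]$ and $[V]$ are positive on the compact set
$$\bigl\{(y',s,t);\ |y'|=R,\ s,t\ge0,\ s+t\le2\bigr\}.$$
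By the $C^1$ convergence, so are $[U_k]$ and $[V_k]$ for large $k$. For such $k$ we thus have
$$h_k(y')>1=h_k(0)\qquad\hbox{for }|y'|=R.$$
The lower semicontinuous function $h_k$ then attains its minimum over $\{|y'|\le R\}$ at an interior point,
and this minimum is at most $1$. This contradicts Lemma~\ref{lemHopf}(ii).
\end{proof}

It is essential here that the ratio in Lemma~\ref{lemDoubling} tends to $1$.
With the usual ratio $2$, Step~3 would only give $h_k>\frac12$ for $|y'|=R$, and no interior minimum would result.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Choose $s_0>0$ such that $f$ is positive and nondecreasing on $[s_0,\infty)$.
Let $K-1$ be the Lipschitz constant of $f$ on $[0,s_0]$, and set $g(s)=f(s)+Ks$ and $G(s)=F(s)+Ks^2/2$.
Then $(u,u)$ solves \eqref{sys} with $g_1=g_2=g$. The function $g$ is nonnegative and nondecreasing, so that $G\le sg$, and
\begin{equation}\label{gsmall}
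g(0)+s\le g(s)\le g(0)+2Ks,\qquad0\le s\le s_0.
\end{equation}
We note that $g$ also satisfies \eqref{hypf}. In the first case this is because $F(s)\ge cs^6$ for large $s$.
In the second case it is because $sg/G\le\max(sf/F,2)$ for large $s$.

Together with \eqref{gsmall}, this gives $m>2$ such that $sg\le mG$ on $(0,\infty)$.
Then $s^{-m}G(s)$ is nonincreasing and, for $t\ge1$ and $s>0$,
$$g(ts)\le\frac{mG(ts)}{ts}\le mt^{m-1}\frac{G(s)}s\le mt^{m-1}g(s).$$
So (A1) holds with $p=q=m-1$, the condition $\alpha>n-3=0$ being automatic.
Next, by \eqref{hypf} for $g$, there are $\delta,s_1>0$ and a sign such that
$\pm(sg-6G)\ge2\delta sg$ for $s\ge s_1$. For $s\le s_1$ we have $0\le G\le sg\le C(s^2+g(0)s)$.
So (A2) holds with $a_1=a_2=\frac12$ and $L$ large. Lemma~\ref{lemKey} now shows that $u$ is monotone.

Assume in addition that $f(s)/s\to\infty$, and suppose that $u(z_k)\to\infty$ for some $z_k\in\R^3_+$.
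We use \eqref{resc} with $\rho_k=1$. By \eqref{growthk}, $g(P_k)/P_k=\phi_k(1)\le C$, so $(P_k)$ is bounded.
By Lemma~\ref{lemCompact}, there is $t>0$ such that $te_3\notin\Sigma$. Along a subsequence, monotonicity then gives
$$u(z_k)\le u(z_k+te_3)=P_kU_k(te_3)\le C,$$
a contradiction. Hence $u$ is bounded. Finally, for $n=3$, $f\in C^1$ and $f(0)\ge0$,
bounded solutions of \eqref{pb} depend only on $x_3$ by \cite{BCN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Assertion (i) is contained in \cite{GS} if $p=5$, and otherwise follows from (ii) with $q=p$ and $v=u$.

Let $(u,v)$ solve \eqref{LES} under the assumptions of (ii) or (iii). This is \eqref{sys} with $K=0$.
In case (iii), the first inequality implies $pq>1$, so (A1) holds.
In case (ii), (A1) holds with both growth exponents replaced by $\max(p,q,2)$.
Since $\frac n{p+1}+\frac n{q+1}\ne n-2$, we may choose $a_1,a_2$ with $a_1+a_2=n-2$ such that
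$a_1-\frac n{p+1}$ and $a_2-\frac n{q+1}$ are equal and nonzero. They are positive in case (iii).
Thus (A2) and (A3) hold with $L=0$, and $u,v$ are monotone by Lemma~\ref{lemKey}.

As $K=L=0$, we may use \eqref{resc} with $z_k=0$ and $\rho_k=k\ge3$.
By Lemma~\ref{lemCompact}, there is $t>1$ such that $te_n\notin\Sigma$. Along a subsequence, we then have
\begin{equation}\label{Qk}
0<v(e_n)\le v(kte_n)=Q_kV_k(te_n)\le CQ_k.
\end{equation}
On the other hand, $U_k$ is positive and superharmonic. By \eqref{lower} and the maximum principle,
$$U_k(y)\ge c\bigl(|y-e_n|^{2-n}-1\bigr),\qquad\tfrac12\le|y-e_n|\le1.$$
Taking $y=e_n/k$, we obtain $u(e_n)/P_k\ge c/k$, that is, $P_k\le Ck$.
Since $k^2Q_k^p/P_k=\phi_k(1)\le C$, it follows that $Q_k^p\le C/k$. This contradicts \eqref{Qk}.
\end{proof}

\end{document}
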